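\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Blowdown and volume growth of $\kappa$-solutions]{The blowdown and the volume growth of $\kappa$-solutions}
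\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $n$-dimensional $\kappa$-solutions of the Ricci flow that contain no line and whose asymptotic shrinker is a product $\R^k\times N$ with $N$ compact. By a theorem of Perelman, balls of radius $r$ have volume $o(r^n)$. We prove that their volume is in fact $O(r^{2n/3+\eps})$, and that the blowdown of each time-slice is a convex Euclidean cone of dimension at most $n/3$. Both bounds are sharp. For steady solitons in this class, the volume growth exponent exists and is an integer multiple of $1/2$. The proof carries the fine cylindrical analysis of Du and Haslhofer over to Ricci flow, with the help of a new tail estimate for the Lichnerowicz heat equation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Regions of high curvature in Ricci flow are often modelled on $\kappa$-solutions. These are the complete nonflat ancient flows $(M^n,g(t))_{t\le0}$ that have bounded nonnegative curvature operator and are $\kappa$-noncollapsed at all scales. By work of Perelman \cite{Per} and Munteanu--Wang \cite{MW}, the parabolic rescalings of a $\kappa$-solution at $t=-\infty$ converge to an asymptotic shrinker, which is a finite quotient of the product of a Euclidean space and a compact symmetric space. We say that the flow is \emph{asymptotic to $\R^k\times N$} if its asymptotic shrinker is isometric to such a product. Here $N$ is compact and need not be irreducible or simply connected. The only case excluded is that of a quotient acting nontrivially on the Euclidean factor.

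Our subject is the geometry of $\kappa$-solutions at scales far above the parabolic one. Since Euclidean factors can be removed, we assume that the flow does not split off a line.

\begin{definition}[blowdown]
The \emph{blowdown} of the time-slice $(M,g(t_0))$ is the pointed Gromov--Hausdorff limit of $(M,\lambda^2g(t_0),x_0)$ as $\lambda\to0$.
\end{definition}

This limit exists and is a metric cone. Perelman's theorem that the asymptotic volume ratio vanishes \cite[11.4]{Per} says precisely that its dimension is at most $n-1$. For mean curvature flow, Choi--Haslhofer--Hershkovits \cite{CHH} and Du--Haslhofer \cite{DH} improved the analogous general bound, and Haslhofer \cite{Has} asked for a Ricci flow version in dimension four. We obtain the optimal bound in every dimension.

\begin{theorem}[blowdown of $\kappa$-solutions]\label{thm_cone}
Let $(M^n,g(t))$ be a $\kappa$-solution that is asymptotic to $\R^k\times N$ and does not split off a line. Then the blowdown of every time-slice is isometric to a closed convex cone in a Euclidean space, and its dimension is at most $n/3$.
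\end{theorem}

The blowdown does not see directions that grow sublinearly. The next result controls those as well.

\begin{theorem}[quantized volume growth]\label{thm_vol}
Under the same assumptions there is an integer $d$ with $0\le d\le n/3$ such that for every $x\in M$
\begin{equation}
\lim_{t\to-\infty}\frac{\log\vol_t B_t(x,|t|)}{\log|t|}=\frac{n+d}{2}.
\end{equation}
The blowdown of every time-slice has dimension at most $d$.
\end{theorem}

\begin{corollary}[volume growth of time-slices]\label{cor_vol}
Under the same assumptions, for all $x,t_0$ and $\eps>0$ we have
\[
\vol_{t_0}B_{t_0}(x,r)=O\big(r^{\frac{n+d}2+\eps}\big)=O\big(r^{\frac{2n}3+\eps}\big)\qquad(r\to\infty).
\]
If the flow is a steady gradient soliton, then $1\le d\le n/3$ and $\vol B(x,r)=r^{\frac{n+d}2+o(1)}$.
\end{corollary}

To deduce the corollary, note that $B_{t_0}(x,r)\subset B_{t_0-r}(x,Cr)$ by the distance distortion estimate, and that the volume form increases backwards in time. Now apply Theorem \ref{thm_vol} and the Bishop--Gromov inequality. On a steady soliton $g(t)$ is the pullback of $g(0)$ by a diffeomorphism that moves points by at most $C|t|$, so the comparison can be reversed. Moreover $d\geq 1$, because the blowdown of a noncompact manifold is not a point.

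These results are sharp. For any $1\le d\le n/3$, take a product of $d$ Bryant solitons, each of dimension at least three, with total dimension $n$. Its blowdown is the orthant $[0,\infty)^d$, and its volume growth exponent is $(n+d)/2$. Near the upper end of the range we have rigidity.

\begin{theorem}[extremal case]\label{thm_rigid}
If $3d\ge n-1$ in Theorem \ref{thm_vol}, then the flow is a steady gradient soliton.
\end{theorem}

For compact solutions our proof gives a gap for the diameter.

\begin{corollary}[diameter gap]\label{cor_diam}
If $M$ in Theorem \ref{thm_vol} is compact, then as $t\to-\infty$ either $\diam_tM=|t|^{1/2+o(1)}$ or $\diam_tM=|t|^{1+o(1)}$.
\end{corollary}

Let us compare this with earlier work. Three-dimensional $\kappa$-solutions are classified \cite{Br,BDS}. Bamler--Lai \cite{BL} derived precise asymptotics for ancient flows asymptotic to a round cylinder $\R^k\times S^{n-k}$. For the four-dimensional classification problem see Hebbar--\v Se\v sum \cite{HS}, Deng \cite{De}, Fang \cite{Fa} and \cite{4d}. We claim no novelty where our statements overlap with these works. The new feature here is that $N$ may have arbitrarily many factors, and this is what allows blowdowns of large dimension. Large families of steady solitons with nonnegative curvature operator were constructed by Lai \cite{Lai}, Chan--Lai--Lee \cite{CLL} and Lavoyer--Peachey \cite{LP}. For noncollapsed steady solitons, Bamler--Chan--Ma--Zhang \cite{BCMZ} proved that the volume grows at least like $r^{(n+1)/2}$. To our knowledge, the best previous upper bound for general $\kappa$-solutions was Perelman's $o(r^n)$; see Deng--Wang--Zhang \cite{DWZ} for an extension of it to nonnegative Ricci curvature.

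\begin{remark}[the assumption on the shrinker]
Our argument does not cover shrinkers $(\R^k\times N)/\Gamma$ where $\Gamma$ acts nontrivially on $\R^k$, since it needs globally defined coordinate functions. We know of no simply connected $\kappa$-solution with such a shrinker.
\end{remark}

The main idea comes from \cite{CHH,DH}. One separates the deviation from the cylinder into neutral and unstable modes. Convexity shows that directions with a neutral mode are short, and the unstable mode can be controlled from every space-time center. We implement this without fixing a gauge, as follows.

In Section \ref{sec_basic}, we recall the facts that we need about $\kappa$-solutions and about the Lichnerowicz heat equation.

In Section \ref{sec_tail}, we show that regions far from the cylinder have little influence on solutions of this equation, although the curvature there can be much larger than $1/|t|$. As in Anderson--Chow \cite{AC} and Brendle \cite{Br}, the Ricci tensor serves as a comparison solution.

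In Section \ref{sec_setup}, we construct $k$ caloric functions that play the role of coordinates on $\R^k$. Their Hessians replace the graph function of \cite{DH}, and each Hessian is dominated either by a neutral mode or by an unstable mode. The integer $d$ counts the unstable directions. Each of them uses up one dimension of $\R^k$ and at least two dimensions of $N$, which explains the bound $3d\le n$.

In Section \ref{sec_neutral}, we prove that long minimizing geodesics avoid the neutral directions. In Section \ref{sec_unstable}, we prove that the flow almost splits along the unstable directions, at almost linear scale. In Section \ref{sec_end}, we deduce the results stated above.

\section{Basic properties of $\kappa$-solutions}\label{sec_basic}

By Hamilton's Harnack inequality \cite{Ha93} we have $\partial_tR\ge0$, so after rescaling $R\le1$. In this section and the next, constants depend only on $n$ and $\kappa$ unless indicated otherwise. For $s\le t$ we have
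\begin{equation}\label{eq_dist}
\dist_t\le\dist_s\le\dist_t+C(t-s),
\end{equation}
see \cite[8.3]{Per}. We also use the long-range curvature estimate (\cite[11.7]{Per}, and \cite[Section 3]{DZ} for general $n$):
\begin{equation}\label{eq_long}
R(x,t)\le\rho^{-2}\quad\Longrightarrow\quad R\le C\rho^{-2}\ \text{ on }B_t(x,\rho)\times(-\infty,t].
\end{equation}

Let $\ell$ be the reduced distance based at $(x_0,t_0)$. Put $\tau=t_0-t$ and $\Box=\partial_t-\Delta$. By \cite[Section 7]{Per} there is $C_0\geq2$ such that, in the weak sense,
\begin{equation}\label{eq_ell}
|\nabla\ell|^2+|\partial_t\ell|+R\le \frac{C_0\ell}{\tau},\qquad \Box\ell\ge\frac{\ell-n/2}{\tau}.
\end{equation}
There are points $z_t$ with $\ell(z_t,t)\le n/2$, and by \cite{Ye}
\begin{equation}\label{eq_quad}
C^{-1}\frac{\dist_t(x,z_t)^2}{\tau}-C\le\ell(x,t)\le C\frac{\dist_t(x,z_t)^2}{\tau}+C.
\end{equation}
For $X=(x,t)$ set
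\[
r(X)=\Big(\frac{\tau}{C_0(1+\ell(X))}\Big)^{1/2}.
\]
Then $Rr^2\le1$, and $\ell$ changes by a bounded amount on the parabolic ball of radius $r(X)$ around $X$. Unless stated otherwise, $t_0=0$.

To \emph{blow down at $t_i\to-\infty$} means to rescale so that $t_i$ becomes $-1$, using $z_{t_i}$ as base point. A subsequence converges smoothly to a nonflat shrinker, and $\ell$ converges to its potential \cite[11.2]{Per}. This shrinker is a finite quotient of the product of a Euclidean space and a compact symmetric space \cite{MW}. Noncollapsing bounds the order of the group, so there are only finitely many possibilities. Since the set of limits is connected, the shrinker does not depend on the sequence. If it is $\R^k\times N$, then $\Ric=g/(2|t|)$ on $N$, and $\ell\to|y|^2/(4|t|)+(n-k)/2$, where $y\in\R^k$.

Let $\nu_{X;s}$ be the conjugate heat kernel measures based at $X$. The universal cover of a $\kappa$-solution is the product of a Euclidean space and of nonflat flows $M_j$ with irreducible holonomy \cite{Ha86,Kot}. The scalar curvature $R_j$ of each $M_j$ satisfies
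\begin{equation}\label{eq_div}
\liminf_{s\to-\infty}|s|\int R_j\,d\nu_{X;s}>0.
\end{equation}
Indeed, the asymptotic shrinker is a product accordingly. Its factor coming from $M_j$ is nonflat, by the rigidity case of the monotonicity of reduced volume. Finally, the heat kernel is at least $(4\pi\tau)^{-n/2}e^{-\ell}$ by \cite[9.5]{Per}.

We regard symmetric $2$-tensors as endomorphisms, with the operator norm, and take time derivatives using Uhlenbeck's trick. The Lichnerowicz heat equation is
\[
Lh:=\Box h-2\Rm*h=0,\qquad(\Rm*h)_{ij}=R_{ipjq}h_{pq}.
\]
It is solved by $\Ric$, by $g+2(t-s)\Ric$, and by $\nabla^2w$ whenever $\Box w=0$. In the last case $\Box\,dw=0$ as well. Write $P_{s,t}$ and $P^0_{s,t}$ for the solution operators of $L$ and of $\Box$ on symmetric $2$-tensors. The map $h\mapsto\Rm*h$ preserves nonnegativity, so $P_{s,t}h\ge P^0_{s,t}h\ge0$ for $h\ge0$.

Let $(Y_s)_{s\le t}$ be backwards Brownian motion starting at $X=(x,t)$, so that $Y_s$ has law $\nu_{X;s}$. We evaluate functions at $(Y_s,s)$, and set
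\[
I_s=\int_s^tR(Y_\sigma)\,d\sigma .
\]
The Feynman--Kac formula (see \cite{HN}) reads
\[
P_{s,t}h(X)=\E[W_sh],
\]
where $W_sh$ is obtained by carrying $h(Y_s)$ to $X$ along the path, solving $h'=2\Rm*h$ in a parallel frame. The maps $W_s$ preserve nonnegativity, and $W_sg\le e^{I_s}g$ because $2\Ric\le Rg$.

\begin{lemma}[exponential moments]\label{lem_exp}
Set $a_0=1/(2C_0)$ and $c_0=1/(8C_0)$. If $0\le a\le a_0$ and $s\le t$, then
\begin{equation}\label{eq_S1}
\E\big[e^{a\ell(Y_s)}\big]\le C\exp\Big(a\sqrt{\tau(t)/\tau(s)}\;\ell(X)\Big).
\end{equation}
If $0\le a\le1$ and $0\le t-s\le c_0\tau(t)$, then
\begin{equation}\label{eq_S2}
\E\big[e^{a\ell(Y_s)+4I_s}\big]\le C\exp\Big(\Big(a+\frac{8C_0(t-s)}{\tau(t)}\Big)\ell(X)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Consider $\Psi=e^{\alpha(\sigma)\ell}$ for $\sigma\in[s,t]$, and use \eqref{eq_ell}. For $\alpha=a\sqrt{\tau(\sigma)/\tau(s)}$ we get $\Box\Psi\ge-\frac{n\alpha}{2\tau}\Psi$, and $\int_s^t\alpha/\tau\le2a$. For $\alpha=a+8C_0(\sigma-s)/\tau(t)\le2$ we get $\Box\Psi\ge(4R-n/\tau)\Psi$. Both claims follow, since $\Psi$ is positive.
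\end{proof}

\section{Tail estimates}\label{sec_tail}

The bound $W_sg\le e^{I_s}g$ is too weak for our purposes, since $I_s$ can be of order $\ell$. On the other hand, the mean of $W_sg$ is exactly $g+2(t-s)\Ric$. We will show that a slightly higher moment is still polynomially bounded. The first step is to prove that paths weighted by $W_s$ spend only a small fraction of their time where the curvature is large.

\begin{lemma}[time spent at high curvature]\label{lem_time}
For every $\eta>0$ there is $\Theta_0=\Theta_0(\eta,n,\kappa)$ with the following property. On any complete $\kappa$-noncollapsed ancient flow with $\Rm\ge0$ and $R\le1$, if $\Theta=t-s\ge\Theta_0$, then
\[
\E\big[I_s\,W_s(g+\Theta\Ric)\big]\le\eta\,\Theta\,(g+\Theta\Ric).
\]
\end{lemma}

\begin{proof}
For $\Theta_1>0$ define $A(\sigma)=\int_{\sigma-\Theta_1}^\sigma P^0_{\sigma',\sigma}\Ric\,d\sigma'$. Then $0\le A\le\Theta_1\Ric$ and $\Box A\le\Ric$.

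\begin{claim}\label{claim_A}
For every $\eta_1>0$ there is $\Theta_1=\Theta_1(\eta_1,n,\kappa)$ such that
\[
R\,\Ric\le\eta_1\big(\Ric+2\Rm*A+R^2g\big).
\]
\end{claim}

\begin{proof}[Proof of the claim]
This is clear where $R\le\eta_1$. Suppose that it fails along a sequence with $\Theta_1\to\infty$. Since $A$ increases with $\Theta_1$, Hamilton's compactness theorem gives a $\kappa$-solution, a point $X=(x,t)$ and a unit vector $e$ such that
\begin{equation}\label{eq_contra}
\Ric(e,e)\ge\eta_1\big(2(\Rm*A)(e,e)+\eta_1^2\big)\quad\text{for all }\Theta_1 .
\end{equation}
Pass to the universal cover. There $A$ is block diagonal with respect to the factors. Let $v$ be a unit vector at $X$ tangent to a nonflat factor $M_j$, and let $K\ge0$ be the solution of the adjoint of $\Box$ that starts from $v\otimes v$ at $X$. By the strong maximum principle \cite{Ha86} and irreducibility, at some earlier time $\sigma_0$ we have $K\ge\chi g_{M_j}$ for a nontrivial bump function $\chi\geq0$. Hence for $\sigma<\sigma_0$
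\[
(P^0_{\sigma,t}\Ric)(v,v)\ge\int\chi(x')\int R_j\,d\nu_{(x',\sigma_0);\sigma}\,d\vol_{\sigma_0}(x').
\]
By \eqref{eq_div}, the integral of the right hand side over $\sigma\in(-\infty,\sigma_0)$ diverges. Thus $A(v,v)\to\infty$ as $\Theta_1\to\infty$, and by monotonicity the convergence is uniform in $v$. So for any $\Lambda$ we eventually have $\Rm*A\ge\Lambda\Ric$ at $X$. This contradicts \eqref{eq_contra}.
\end{proof}

Write $\mathcal J(F)=\int_s^tP_{\sigma,t}F\,d\sigma$, and let $G=g+\Theta\Ric$ at time $t$. Then $\mathcal J(\Ric)\le G$ and $\mathcal J(g)=\Theta G$. Duhamel's formula says that $\mathcal J(LF)=F(t)-P_{s,t}F(s)$. Applying it to $L(Rg)=2|\Ric|^2g-2R\,\Ric$ gives $\mathcal J(R^2g)\le nG$. Since $R\le\Theta^{-1/2}+\Theta^{1/2}R^2$, it follows that
\[
\mathcal J(Rg)\le(n+1)\Theta^{1/2}G.
\]
Next, $2\Rm*A\le\Ric-LA$. So if $\Theta\ge\Theta_1$, then $\mathcal J(2\Rm*A)\le(\Theta+\Theta_1)\Ric\le2G$, and Claim \ref{claim_A} yields
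\[
\mathcal J(R\,\Ric)\le(n+3)\eta_1G.
\]
Finally, the Markov property shows that
\[
\E[I_sW_s(g+\Theta\Ric)]=\int_s^tP_{\sigma,t}\big(R\,P_{s,\sigma}(g+\Theta\Ric)\big)d\sigma\le\mathcal J(Rg)+3\Theta\,\mathcal J(R\,\Ric).
\]
We conclude by choosing first $\eta_1$ small and then $\Theta_0$ large.
\end{proof}

\begin{proposition}[moment estimate]\label{prop_moment}
There is $p\in(0,1/4]$ such that for all $X=(x,t)$ and $s\le t<0$
\[
\E\big[|W_sg|^{1+p}\big]\le C\Big(\frac st\,(1+\ell(X))\Big)^C.
\]
\end{proposition}

\begin{proof}
In the first two steps the base point of $\ell$ is arbitrary. We will fix large constants $b,\Theta,\ell_0$, in this order. Set $p=b/\Theta\le 1/4$, $\mu=pa_0$ and
\[
\mathbf G=g+\Theta r^2\Ric,\qquad\text{so that}\quad g\le\mathbf G\le(1+\Theta)g.
\]

\emph{Step 1.} We claim that if $\ell(X)\ge\ell_0$ and $t'=t-\Theta r(X)^2$, then
\begin{equation}\label{eq_block}
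\E\big[e^{pI_{t'}+\mu\ell(Y_{t'})}W_{t'}\mathbf G\big]\le\tfrac12e^{\mu\ell(X)}\mathbf G(X).
\end{equation}
Fix a unit vector $e$ and let $Z=(W_{t'}\mathbf G)(e,e)$, so $0\le Z\le(1+\Theta)e^{I_{t'}}$. H\"older's inequality gives
\[
\E\big[Ze^{pI_{t'}+\mu\ell(Y_{t'})}\big]\le\E\big[Ze^{4pI_{t'}}\big]^{1-p}\;\E\big[Ze^{-I_{t'}+a_0\ell(Y_{t'})}\big]^p.
\]
By \eqref{eq_S1}, for $\ell_0$ large the last factor is at most $(C\Theta)^{b/\Theta}e^{\mu\ell(X)-a_0b/(3C_0)}$. Choose $b$ with $e^{-a_0b/(3C_0)}\le1/20$, and take $\Theta$ so large that $(C\Theta)^{b/\Theta}\le2$. Since $\mathbf G(e,e)\ge1$, it remains to show
\begin{equation}\label{eq_five}
\E\big[Ze^{4pI_{t'}}\big]\le5\,\mathbf G(e,e).
\end{equation}
Consider any sequence of flows and points with $\ell(X)\to\infty$, rescaled so that $r(X)=1$. By \eqref{eq_ell} we have $r\to1$ locally uniformly. So a subsequence converges to a flow as in Lemma \ref{lem_time}, and $\mathbf G\to g+\Theta\Ric$. By \eqref{eq_S2} the random variables $Ze^{4pI_{t'}}$ are bounded in $L^2$, so their expectations converge. In the limit $0\le I_{t'}\le\Theta$, and thus $e^{4pI_{t'}}\le1+e^{4b}I_{t'}/\Theta$. By Lemma \ref{lem_time}, the limiting expectation is at most $(3+e^{4b}\eta)(g+\Theta\Ric)(e,e)$. Taking $\eta=e^{-4b}$ and $\Theta\ge\Theta_0(\eta)$ proves \eqref{eq_five} for $\ell_0$ large.

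\emph{Step 2.} Fix $s$ and let $\Phi(X)=\E[e^{pI_s}W_sg]$. Let $K(t)$ be the least constant such that $\Phi\le K(t)e^{\mu\ell}\mathbf G$ on $M\times[s,t]$. It is finite because $R\leq1$. We distinguish three cases for $X=(x,t)$.
\begin{itemize}
\item If $\ell(X)\ge\ell_0$ and $t'\ge s$, then $\Phi\le\frac12K(t)e^{\mu\ell}\mathbf G$ at $X$, by \eqref{eq_block} and the Markov property.
\item If $\ell(X)\ge\ell_0$ and $t'<s$, then $\Phi(X)\le Cg$ by \eqref{eq_S2}.
\item If $\ell(X)<\ell_0$, let $t''=\max(s,t-c_0\tau(t))$. Then $\Phi(X)\le CK(t'')g$, by \eqref{eq_S2} and the Markov property.
\end{itemize}
Therefore $K(t)\le C\max(1,K(t''))$. Since $K(s)\le1$, iteration gives
\begin{equation}\label{eq_K}
K(t)\le C\big(\tau(s)/\tau(t)\big)^C.
\end{equation}

\emph{Step 3.} Now let $\ell$ be based at $(x_0,0)$, and let $r=r(X)$. By \eqref{eq_ell} we have $R\le Cr^{-2}$ on $\{x\}\times[t,t+r^2]$. So the reduced distance based at $(x,t+r^2)$ is at most $C$ at $X$. Applying \eqref{eq_K} with this new base point gives $|\Phi(X)|\le C(|s|/r^2)^C$. Since $|W_sg|^{1+p}\le e^{pI_s}\tr W_sg$, the proposition follows.
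\end{proof}

From now on we fix $\delta=a_0p/(1+p)\le a_0/2$. For $0<\delta'\le\delta$ we define
\[
\|h\|_{t,\delta'}=\sup_M e^{-\delta'\ell(\cdot,t)}|h(\cdot,t)|,\qquad\|h\|_t=\|h\|_{t,\delta}.
\]
By a \emph{solution} we mean either a solution $h$ of $Lh=0$ or the differential $h=dw$ of a caloric function, such that $\|h\|_t$ is locally bounded in $t<0$. The Feynman--Kac formula remains valid for such solutions. Indeed, $R$ is bounded, and $\Box e^{2\delta\ell}\ge-\frac{C}{\tau}e^{2\delta\ell}$ provides the uniform integrability. For $1$-forms, $W_s$ is simply parallel transport.

\begin{corollary}[tail estimate]\label{cor_tail}
For $0<\delta'\le\delta$ and $s\le t<0$ we have
\begin{equation}\label{eq_tail}
\E\big[|W_sg|\,e^{\delta'\ell(Y_s)}\big]\le C\Big(\frac st(1+\ell(X))\Big)^C\exp\big(\delta'\sqrt{t/s}\;\ell(X)\big).
\end{equation}
In particular, every solution satisfies
\begin{equation}\label{eq_gain}
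\|h\|_{t,\delta'/2}\le C(\delta',s/t)\,\|h\|_{s,\delta'}\qquad\text{for }s\le16t,
\end{equation}
with a constant that is locally bounded in $s/t$.
\end{corollary}

\begin{proof}
Combine Proposition \ref{prop_moment} with \eqref{eq_S1} by H\"older's inequality. For \eqref{eq_gain}, use $\pm W_sh\le|h(Y_s)|\,W_sg$.
\end{proof}

\section{Setting up the spectral analysis}\label{sec_setup}

From now on the flow is asymptotic to the cylinder $\R^k\times N$, and constants may depend on the flow. Let $m$ be the dimension of the space of parallel symmetric $2$-tensors on $N$. Such a tensor is a combination of the metrics of the irreducible factors of the universal cover, and each factor has dimension at least two. Hence
\begin{equation}\label{eq_count}
k+2m\le n.
\end{equation}

On the shrinking cylinder, every solution lies in the Gaussian $L^2$-space and can be expanded into modes $|t|^{-\lambda}h_\lambda(y/\sqrt{|t|},\cdot)$. We call the numbers $\lambda$ the \emph{exponents}. They are discrete and have finite multiplicity.

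\begin{lemma}[spectrum]\label{lem_spec}
For the Lichnerowicz heat equation on the cylinder, the two largest possible exponents are $1$ and $\frac12$. The corresponding modes are
\[
|t|^{-1}K\quad\text{(unstable)}\qquad\text{and}\qquad|t|^{-1}\sum_{a=1}^ky_aK_a\quad\text{(neutral)},
\]
where $K$ and $K_a$ are parallel symmetric $2$-tensors on $N$. For differentials of caloric functions, the modes $dy_a$ have exponent $0$, and all other exponents are at most $-\gamma_1$ for some $\gamma_1>0$.
\end{lemma}

The names refer to the fact that $\nabla^2y_a$ is half the derivative of the metric in the direction $y_a$. So the two types of modes correspond to a linear and to a quadratic variation of $N$ along $\R^k$, as in \cite{DH}.

\begin{proof}
Normalize $\Ric_N=g/2$. The statement about caloric functions follows from Lichnerowicz's bound $\lambda_1(N)>\frac12$. Components of $h$ with an index in $\R^k$ solve $\Box h=0$, so their exponents are nonpositive. On $\Sym^2T^*N$ the exponents are $1-\mu-j/2$, where $j$ is a Hermite degree and $\mu\geq 0$ is an eigenvalue of the Lichnerowicz Laplacian of $N$. We must show that $\mu>\frac12$ for nonparallel eigentensors.

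Write the universal cover of $N$ as $G/H$, with $G$ simply connected and with isotropy representation $\mathfrak p$. The Lichnerowicz Laplacian is the Casimir operator of $G$, normalized to be $1$ on the adjoint representation \cite{Koi}. Its kernel consists of the parallel tensors. By Freudenthal's formula, every nontrivial irreducible representation of a compact simple group has Casimir eigenvalue at least $\frac38$. The eigenvalue is at most $\frac12$ only for the standard representations of $\mathrm{SU}(q)$ and $\mathrm{Sp}(q)$, their duals, and the $7$-dimensional representation of $G_2$.

So if $0<\mu\le\frac12$, then exactly one simple factor of $G$ acts nontrivially, through one of these representations, and we may assume that $G/H$ is irreducible. By Frobenius reciprocity, the representation must share an $H$-type with $\Sym^2\mathfrak p$. This is impossible if $H$ contains a central element of $G$ that acts nontrivially in the representation. Three cases remain.
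\begin{itemize}
\item For $\mathrm{SU}(q)/\mathrm{SO}(q)$ with $q$ odd, the highest weights in $\Sym^2\mathfrak p$ are among $(4),(2,2),(2),(0)$. The vector representation does not occur.
\item For the group manifold $G_2$, we have $\Sym^2\mathfrak p=\mathbf 1+\mathbf{27}+\mathbf{77}$.
\item For $G_2/\mathrm{SO}(4)$, we have $\mathbf 7=(\mathbf2,\mathbf2)+(\mathbf3,\mathbf1)$ and $\mathfrak p=(\mathbf4,\mathbf2)$. Thus $\Sym^2\mathfrak p=(\mathbf7,\mathbf3)+(\mathbf3,\mathbf3)+(\mathbf5,\mathbf1)+(\mathbf1,\mathbf1)$.
\end{itemize}
In none of these cases is there a common type.
\end{proof}

Corollary \ref{cor_tail} and interior estimates give the following compactness principle, which we use repeatedly. Blow down at $t_i\to-\infty$, and suppose that the rescaled solutions $h_i$ have bounded norm at some time $s$. Then a subsequence converges smoothly on $(s,0)$ to a solution on the cylinder. Moreover, by the gain in the weight in \eqref{eq_gain}, the norms $\|h_i\|_t$ converge to the norm of the limit for all $t\ge s/16$.

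The next lemma plays the role of the Merle--Zaag lemma \cite{MZ}, in the three-annulus form of Simon \cite{Sim}.

\begin{lemma}[growth alternative]\label{lem_alt}
Suppose that $\gamma$ is not an exponent. Then there are $\Lambda\ge16$ and $t_*<0$ with the following property. Call a solution \emph{$\gamma$-growing at $t$} if $\|h\|_t\ge\Lambda^\gamma\|h\|_{\Lambda t}$. If $h$ is $\gamma$-growing at $t\le t_*$, then it is $\gamma$-growing at $t/\Lambda$.
\end{lemma}

\begin{proof}
On the cylinder, write $h=h_++h_-$ for the parts with exponents above and below $\gamma$. The part $h_+$ lies in a finite dimensional space of tensors that are polynomial in $y$. Together with Mehler's formula, this gives $\beta>0$ such that for $s/t$ large
\[
\|h_-\|_t\le C(s/t)^{\gamma-\beta}\|h\|_s,\qquad\|h_+\|_s\le C(s/t)^{-\gamma-\beta}\|h\|_t.
\]
Suppose that the lemma fails for some $\Lambda$ along a sequence $t_i\to-\infty$. Blowing down, we get a solution on the cylinder with $\|h\|_{-1}=1$, $\|h\|_{-\Lambda/16}\le C\Lambda^{-\gamma}$ and $\|h\|_{-1/\Lambda}\le\Lambda^\gamma$. Here $C$ is independent of $\Lambda$. It follows that $1\le C\Lambda^{-\beta}$, which is false for $\Lambda$ large.
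\end{proof}

We record a consequence. An ancient solution with $\|h\|_t=o(|t|^{-\gamma})$ as $t\to-\infty$ is $\gamma$-growing at every $t\le t_*$, because otherwise it would fail to be so at all times $\Lambda^jt$. Now let $h_i$ be nonzero solutions with this decay, and let $t_i\to-\infty$. Then the blowdowns of $h_i/\|h_i\|_{t_i}$ subconverge to a nonzero ancient solution on the cylinder that contains only exponents above $\gamma$. We call it a \emph{normalized limit}.

\begin{proposition}[unstable solutions]\label{prop_U}
Let $\mathcal U$ be the space of ancient solutions of $Lh=0$ with $\|h\|_t=O(|t|^{-3/4})$. Then $\Ric\in\mathcal U$ and $\dim\mathcal U\le m$. Moreover, $\|h\|_{t,\delta'}\le|t|^{-1+o(1)}$ for all $h\in\mathcal U$ and $0<\delta'\le\delta$.
\end{proposition}

\begin{proof}
We have $\Ric\in\mathcal U$ by \eqref{eq_ell}. Taking $\gamma=2/3$, we see that all normalized limits are of the form $K/|t|$. So $\|h\|_{16t}/\|h\|_t\to1/16$ for $h\ne0$, which gives the decay for $\delta'=\delta$. For smaller $\delta'$ use \eqref{eq_gain}. Suppose that $\dim\mathcal U>m$. Then along a blowdown sequence we can choose $0\neq h_i\in\mathcal U$ that are $L^2$-orthogonal on $\{|y|\le1\}\times N\times\{-1\}$ to all parallel tensors on $N$. The normalized limit would vanish, which is impossible.
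\end{proof}

\begin{proposition}[caloric coordinates]\label{prop_V}
There is a $k$-dimensional space $V$ of ancient caloric functions, modulo constants, with the following properties. For all sequences $w_i\in V\setminus\{0\}$, every normalized limit of $dw_i$ is a nonzero combination of $dy_1,\dots,dy_k$. Moreover, $\|dw\|_t=|t|^{o(1)}$ uniformly on the unit sphere of $V$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem_alt} with $\gamma=-\gamma_1/3$, and blow down at $s_i=\Lambda^it_*$. Transplant the functions $y_a$ to $M$, cutting them off with bounded gradient at radii that tend slowly to infinity. Their heat flows starting at time $s_i$ span a space $V_i$, and the blowdowns of these heat flows converge to $y_a$. Since $\gamma<0$, for $i$ large the differentials of all elements of $V_i$ are $\gamma$-growing at $s_i/\Lambda$. By Lemma \ref{lem_alt},
\[
\|dw\|_{\Lambda^jt_*}\le\Lambda^{j\gamma_1/3}\|dw\|_{t_*}\qquad(w\in V_i,\ 0\le j\le i).
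\]
In particular, $\|dw\|_{t_*}$ is a norm on the $k$-dimensional space $V_i$. By \eqref{eq_gain}, suitable bases of $V_i$ subconverge, together with these norms. We obtain a $k$-dimensional space $V$ of ancient caloric functions with $\|dw\|_t=O(|t|^{\gamma_1/3})$. Taking now $\gamma=-2\gamma_1/3$, we see that normalized limits have exponent $0$. Hence $\|dw\|_{16t}/\|dw\|_t\to1$ uniformly in $w$, which gives the last claim.
\end{proof}

In particular, along any blowdown sequence the spaces $\{\nabla w:w\in V\}$ converge to the space $\R^k$ of parallel vector fields on the cylinder. We define
\begin{equation}
V_0=\{w\in V:\nabla^2w\in\mathcal U\},\qquad d=\dim V_0,
\end{equation}
and fix a linear complement $V_1$ of $V_0$ in $V$. After passing to a subsequence, the gradients of the elements of $V_0$ converge to a $d$-dimensional subspace $\Pi\subset\R^k$. We call it the space of \emph{unstable directions}.

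\begin{proposition}[neutral dominance]\label{prop_neutral}
For all sequences $w_i\in V_1\setminus\{0\}$, every normalized limit of $\nabla^2w_i$ is a nonzero neutral mode. Moreover, $\|\nabla^2w\|_t=|t|^{-1/2+o(1)}$ uniformly on the unit sphere of $V_1$.
\end{proposition}

\begin{proof}
Interior estimates at scale $r(X)$ and \eqref{eq_gain} give $\|\nabla^2w\|_t\le|t|^{-1/2+o(1)}$. Taking $\gamma$ slightly below $\frac12$, we see that normalized limits exist and contain only the exponents $\frac12$ and $1$.

Now apply Lemma \ref{lem_alt} with $\gamma=\frac34$. If $0\ne w\in V_1$, then $\nabla^2w\notin\mathcal U$. So $\nabla^2w$ fails to be $\frac34$-growing at some time $\Lambda^jt_*$, and hence at all earlier times of this form. Failure at a given time is an open condition on $w$. By compactness of the unit sphere, one $j$ therefore works for all $w$. It follows that normalized limits are $O(|t|^{-3/4})$ along a sequence $t\to0$, which excludes the exponent $1$. The rate follows as before.
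\end{proof}

\section{Analysis in the neutral directions}\label{sec_neutral}

In this section we show that long minimizing geodesics starting at $z_t$ point in unstable directions. This is the counterpart of the inclusion of the blowdown in the kernel of a quadratic form in \cite{DH}. We first turn Proposition \ref{prop_neutral} into a lower bound for the curvature.

\begin{lemma}[curvature in neutral directions]\label{lem_curv}
Blow down at times $-T_i\to-\infty$. Let $\xi_i$ be tangent vectors at space-time points $X_i$, converging to a vector $\xi\in\R^k\setminus\Pi$ at a point of the cylinder. In the rescaled flows, consider the quadratic forms $F_i(e,e)=|\Rm(\xi_i\wedge e)|^2$. Then $|F_i|\ge T_i^{-o(1)}$, and every limit of $F_i/|F_i|$ vanishes on $\R^k$.
\end{lemma}

\begin{proof}
Write $\xi_i=\nabla w_i+\zeta_i$, where $w_i\in V$ and $\zeta_i$ is orthogonal to all gradients of elements of $V$. Then $\zeta_i\to0$, and after passing to a subsequence its direction converges to a unit vector $\zeta\in TN$. (If $\zeta_i=0$, ignore the corresponding terms.)

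Since $\xi\notin\Pi$, Proposition \ref{prop_V} shows that the $V_1$-component of $w_i$ has size at least $T_i^{-o(1)}$, while its $V_0$-component has size at most $T_i^{o(1)}$. Here we rescale functions so that the length of the gradient is preserved. By Propositions \ref{prop_U} and \ref{prop_neutral}, there are numbers $\alpha_i\ge T_i^{-o(1)}$ such that, in the rescaled flows, $\alpha_i^{-1}\nabla^2w_i$ subconverges to a nonzero neutral mode $|t|^{-1}\sum y_aK_a$.

The Ricci identity expresses $\Rm(\nabla w_i\wedge e)$ as the antisymmetrized derivative of $\nabla^2w_i$. Consequently, up to sign,
\[
\alpha_i^{-1}\Rm(\nabla w_i\wedge e)\to|t|^{-1}\sum_a\partial_{y_a}\wedge K_ae,\qquad|\zeta_i|^{-1}\Rm(\zeta_i\wedge e)\to\Rm(\zeta\wedge e).
\]
Both limits are nonzero linear maps of $e$ that vanish on $\R^k$. They take values in the orthogonal subspaces $\R^k\wedge TN$ and $\Lambda^2TN$, so they cannot cancel. Hence $|F_i|$ is comparable to $\alpha_i^2+|\zeta_i|^2$, and the lemma follows.
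\end{proof}

\begin{theorem}[long geodesics]\label{thm_geo}
Let $0<\eps<1$ and $T_i\to\infty$. Let $v_i$ be the initial unit vectors of minimizing $g(-T_i)$-geodesics that start at $z_{-T_i}$ and have length at least $T_i^{1/2+\eps}$. Then the distance from $v_i$ to $\{\nabla u(z_{-T_i},-T_i):u\in V_0\}$ tends to zero.
\end{theorem}

The proof runs an almost convex function through the heat equation, as Ni \cite{Ni} did for Busemann functions. Curvature in the direction $v_i$ would make its Hessian grow too fast.

\begin{proof}
Blow down at $-T_i$, so that the geodesics have lengths $L_i\ge T_i^\eps$. They subconverge to a ray, whose direction $v$ must lie in $\R^k$. Suppose that the component $v^\perp$ of $v$ orthogonal to $\Pi$ is nonzero.

Let $\rho_i$ be the distance, at time $-1$, from the far endpoint of the geodesic. Set
\[
b_i=\max\Big(0,\ \sqrt2L_i-\sqrt{\rho_i^2+L_i^2}\Big).
\]
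By Hessian comparison, $\nabla^2b_i\ge-g/L_i$ in the barrier sense. By Greene--Wu smoothing \cite{GW}, we may replace $b_i$ by a uniformly $o(1)$-close smooth function with bounded Hessian that satisfies $|\nabla b_i|\le2$ and $\nabla^2b_i\ge-2g/L_i$. Let $u_i$ be its heat flow starting at time $-1$, and put
\[
h_i=\nabla^2u_i+\frac2{L_i}\big(g+2(t+1)\Ric\big).
\]
Then $Lh_i=0$ and $h_i\ge0$. Since $|\nabla u_i|\le2$, interior estimates and \eqref{eq_ell} give
\begin{equation}\label{eq_upper}
\|h_i\|_t\le C|t|^{-1/2}+CT_i^{-\eps}|t|^{-1}\qquad(-\tfrac12\le t<0).
\end{equation}

A subsequence of $b_i$ converges to a convex function $b\ge0$ on the cylinder. It depends only on $y$, it is $\frac1{\sqrt2}$-Lipschitz, and it grows with slope $\frac1{\sqrt2}$ along the ray. As $|v-v^\perp|<1$, it is not invariant under translation in the direction $v^\perp$. Being nonnegative, it is then not affine along all lines in this direction. Hence the limit $h$ of $h_i$, which is the Hessian of the heat flow of $b$, satisfies $h(v^\perp,v^\perp)>0$ for $t>-1$.

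Choose vector fields $e_i\to v^\perp$, and set $\xi_i=h_i(e_i)/\sqrt{h_i(e_i,e_i)}$ on a fixed compact region $\Omega$ of space-time with $-\frac12\le t\le-\frac14$. Then $h_i\ge\xi_i\otimes\xi_i$. The limit of $\xi_i$ lies in $\R^k$ and has positive inner product with $v^\perp$, so it is not in $\Pi$. Since $0\le\Rm\le C$ on $\Omega$, we have
\[
(\Rm*h_i)(e,e)\ge\langle\Rm(\xi_i\wedge e),\xi_i\wedge e\rangle\ge cF_i(e,e),
\]
with $F_i$ as in Lemma \ref{lem_curv}. That lemma applies to every sequence of points in $\Omega$, so its conclusions hold uniformly there. Let $\chi$ be a fixed bump function supported in $\Omega$, and let $\tilde h_i$ be the solution of $L\tilde h_i=0$ with
\[
\tilde h_i(-\tfrac14)=\int_{-1/2}^{-1/4}P^0_{\sigma,-1/4}\Big(\chi\frac{F_i}{|F_i|}\Big)d\sigma.
\]
Duhamel's formula for $\Box h_i=2\Rm*h_i$ and the maximum principle yield
\begin{equation}\label{eq_comp}
h_i\ge T_i^{-o(1)}\tilde h_i\ge0\qquad(t\ge-\tfrac14).
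\end{equation}

The $\tilde h_i$ subconverge to a nonnegative solution on the cylinder whose trace over $TN$ has positive Gaussian mean. So this limit contains a nonzero unstable mode. Thus there is a fixed rescaled time at which $\tilde h_i$ is $\frac34$-growing for all large $i$. By Lemma \ref{lem_alt}, this persists as long as the unrescaled time is at most $t_*$. Since $T_i^{1-\eps}\to\infty$, we find rescaled times $t_i$ with $|t_i|$ comparable to $T_i^{-\eps}$ such that $\|\tilde h_i\|_{t_i}\ge c|t_i|^{-3/4}$. Combining this with \eqref{eq_upper} and \eqref{eq_comp}, we get
\[
T_i^{3\eps/4-o(1)}\le CT_i^{\eps/2}.
\]
This is a contradiction.
\end{proof}

\section{Analysis in the unstable directions}\label{sec_unstable}

So far the functions in $V_0$ are only well controlled at distance $O(\sqrt{|t|})$ from $z_t$. The following estimate holds at every space-time point. It takes the place of the fact that the fine cylindrical vector in \cite{DH} is independent of the center.

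\begin{proposition}[Hessian estimate at all centers]\label{prop_hess}
Let $u\in V_0$ and $\eps>0$. At every point $X=(x,t)$ with $t\le-1$, setting $D=|t|+\ell(X)$, we have
\[
\pm\nabla^2u\le C_\eps D^\eps\big(\Ric+D^{-3}g\big).
\]
\end{proposition}

\begin{proof}
Let $s=-(1+D)^3$ and $0<\delta'\le\delta/2$. Then $\sqrt{t/s}\,\ell(X)\le1$, so \eqref{eq_tail} gives $\E[|W_sg|e^{\delta\ell(Y_s)}]\le C|s|^{C_1}$, with $C_1$ independent of $\delta'$. We treat the event $\ell(Y_s)\le(2C_1/\delta)\log|s|$ and its complement separately. Using $\E[W_sg]=g+2(t-s)\Ric$, we obtain
\[
\E\big[e^{\delta'\ell(Y_s)}W_sg\big]\le|s|^{2C_1\delta'/\delta}\big(g+2|s|\Ric\big)+Cg.
\]
By Proposition \ref{prop_U}, $\|\nabla^2u\|_{s,\delta'}\le C(\delta')|s|^{-1+\delta'}$. The claim now follows from the Feynman--Kac formula by taking $\delta'$ small.
\end{proof}

\begin{lemma}[Lipschitz bound]\label{lem_lip}
The limit $\|u\|=\lim_{t\to-\infty}|\nabla u(z_t,t)|$ exists for $u\in V_0$ and defines a Euclidean norm on $V_0$. Moreover, $|\nabla u|\le\|u\|$ everywhere.
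\end{lemma}

\begin{proof}
Fix any space-time point $X$. Since $\Box|\nabla u|^2=-2|\nabla^2u|^2$ (with the Hilbert--Schmidt norm), we have
\[
\int|\nabla u|^2d\nu_{X;s}=|\nabla u(X)|^2+2\int_s^t\!\int|\nabla^2u|^2d\nu_{X;\sigma}\,d\sigma .
\]
By \eqref{eq_S1}, the inner integral is $O(|\sigma|^{-3/2})$. So the left hand side increases to a finite limit as $s\to-\infty$. By \eqref{eq_S1}, \eqref{eq_gain} and Proposition \ref{prop_V}, it equals $(1+o(1))|\nabla u(z_s,s)|^2$.
\end{proof}

Let $U=(u_1,\dots,u_d)$ be an orthonormal basis of $V_0$. Then $U(\cdot,t):M\to\R^d$ is $1$-Lipschitz, and the gradients $\nabla u_a(z_t,t)$ are almost orthonormal for $t\ll0$.

\begin{theorem}[almost splitting at almost linear scale]\label{thm_split}
Let $0<\eps<1/20$, and let $t=-T$ with $T$ large. Then the component $\Sigma$ of $\{U=U(z_t)\}$ through $z_t$ is a closed submanifold contained in $B_t(z_t,T^{1/2+\eps})$. For $\sqrt T\le\varrho\le T^{1-5\eps}$ there is an open set $\Omega_\varrho\subset M$ such that
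\[
B_t(z_t,\varrho)\subset\Omega_\varrho\subset B_t(z_t,T^{1/2+\eps}+2\varrho),\qquad U(\Omega_\varrho)=B(U(z_t),\varrho),
\]
and
\[
\vol_t\Omega_\varrho=(1+o(1))\,\omega_d\,\varrho^d\vol_t\Sigma,
\]
where $\omega_d$ is the volume of the unit ball in $\R^d$.
\end{theorem}

\begin{proof}
Write $z=z_t$ and $\rho^2=T^{1-3\eps}$. By \eqref{eq_ell} and \eqref{eq_quad}, we have $R\le\frac12\rho^{-2}$ on $B_t(z,2T^{1/2+\eps})$.

Consider any $x\in B_t(z,T)$ with $R(x,t)\le\rho^{-2}$, and let $H=\nabla^2u_a$. By \eqref{eq_long} and Proposition \ref{prop_hess}, we have $|H|\le CT^\eps\rho^{-2}$ on $B_t(x,\rho)\times[t-\rho^2,t]$. Interior estimates then give $|\nabla^2H|\le CT^\eps\rho^{-4}$ at $(x,t)$. Taking the divergence of $\operatorname{div}H=\nabla\tr H+\Ric(\nabla u_a)$ yields
\[
\tfrac12\langle\nabla R,\nabla u_a\rangle=\operatorname{div}\operatorname{div}H-\Delta\tr H-\langle\Ric,H\rangle.
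\]
So at every such point $x$ we have
\begin{equation}\label{eq_drift}
|\nabla^2U|\le CT^\eps\rho^{-2},\qquad|\langle\nabla R,\nabla u_a\rangle|\le CT^\eps\rho^{-4}.
\end{equation}
In particular, the $\nabla u_a$ are almost orthonormal on $B_t(z,2T^{1/2+\eps})$.

Suppose that $\Sigma$ contains a point at distance $T^{1/2+\eps}$ from $z$. Join $z$ to it by a minimizing geodesic with initial unit vector $v$. Since $U$ takes the same value at both ends, \eqref{eq_drift} gives $|dU(v)|\le CT^{-1/2+5\eps}$. For $T$ large, this contradicts Theorem \ref{thm_geo}. This proves the first assertion. If $d=0$, then $\Sigma=M$, and we take $\Omega_\varrho=M$.

For $q\in\R^d$, let $Z_q$ be the vector field in the span of the $\nabla u_a$ with $dU(Z_q)=q$. Let $|q|\le T^{1-5\eps}$, and follow the flow of $Z_q$ for unit time, starting on $\Sigma$. As long as $R\le\rho^{-2}$ and the $\nabla u_a$ stay almost orthonormal, \eqref{eq_drift} shows that $\rho^2R$ and $\langle\nabla u_a,\nabla u_b\rangle$ change by at most
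\[
CT^{1-5\eps}\,T^\eps\rho^{-2}=CT^{-\eps},
\]
and that $|\nabla Z_q|\le CT^{-\eps}$. By continuity these conditions persist. So the time-one map $\phi_q$ is defined on $\Sigma$, it is $(1+o(1))$-bi-Lipschitz, and $U\circ\phi_q=U(z)+q$.

Therefore $(x,q)\mapsto\phi_q(x)$ maps $\Sigma\times\{|q|<\varrho\}$ diffeomorphically onto an open set $\Omega_\varrho$. The coarea formula gives its volume. Its boundary lies in $\{|U-U(z)|=\varrho\}$ and $U$ is $1$-Lipschitz, so $\Omega_\varrho$ contains $B_t(z,\varrho)$. The other inclusion follows from $|Z_q|\le2|q|$.
\end{proof}

\section{Proofs of the main theorems}\label{sec_end}

We now assume in addition that the flow does not split off a line. Then the map $V_0\to\mathcal U$, $u\mapsto\nabla^2u$, is injective. Hence Proposition \ref{prop_U} and \eqref{eq_count} give
\begin{equation}\label{eq_third}
d\le k,\qquad d\le m,\qquad3d\le k+2m\le n.
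\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_cone}]
We show that the blowdown embeds isometrically into $\R^d$. Fix $t=-T\ll0$ and write $z=z_t$. Let $\gamma:[0,l]\to M$ be a minimizing unit speed geodesic from $z$ to a point $x$, with $l\ge T$ and $\gamma'(0)=v$. By Taylor's formula,
\[
U(x)-U(z)-l\,dU(v)=\int_0^l(l-\sigma)\nabla^2U(\gamma',\gamma')\,d\sigma.
\]
We estimate the right hand side by Proposition \ref{prop_hess} with $\eps=\frac1{10}$, noting that $T\le D\le C(T+\sigma^2/T)$ at $\gamma(\sigma)$. On $[0,\sqrt T]$ we use $R\le C/T$, and on $[l-1,l]$ we use $R\le1$. We cover the rest dyadically from both ends, and use the second variation formula in the form
\[
\int_a^{2a}\Ric(\gamma',\gamma')\,d\sigma+\int_{l-2a}^{l-a}\Ric(\gamma',\gamma')\,d\sigma\le\frac Ca\qquad(0<a\le l/3).
\]
Summing up, we obtain
\begin{equation}\label{eq_taylor}
|U(x)-U(z)-l\,dU(v)|\le CT^{-2/5}l+Cl^{1/5}\log l\le CT^{-1/4}l.
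\end{equation}

Let $x',l',v'$ be a second set of such data. By Toponogov's theorem, $\dist_t(x,x')\le|lv-l'v'|$. By Theorem \ref{thm_geo}, the vectors $v$ and $v'$ are close to the span of the $\nabla u_a(z,t)$, on which $dU$ is almost an isometry. Together with \eqref{eq_taylor} and Lemma \ref{lem_lip}, this gives
\[
0\le\dist_t(x,x')-|U(x,t)-U(x',t)|\le\eta(t)(l+l'),
\]
where $\eta(t)\to0$ as $t\to-\infty$.

Now we return to time $-1$. The distances at times $t$ and $-1$ differ by a bounded amount, by \eqref{eq_dist}. Since $\partial_tU=\Delta U$, Proposition \ref{prop_hess} shows that $U(\cdot,t)-U(\cdot,-1)$ grows sublinearly in space. As $t$ was arbitrary, the map $U(\cdot,-1)$ distorts distances on $B_{-1}(x_0,r)$ by $o(r)$ as $r\to\infty$. So the blowdown of $(M,g(-1))$ is isometric to a closed subset of $\R^d$. This subset is convex because the blowdown is a geodesic space, and it is a cone because the blowdown is a metric cone. By \eqref{eq_dist}, all time-slices have the same blowdown. We conclude by \eqref{eq_third}.
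\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_vol}]
The bound for the blowdown was just shown. For the volume, apply Theorem \ref{thm_split} first with $\varrho=\sqrt T$. Noncollapsing and the Bishop--Gromov inequality give
\[
cT^{n/2}\le T^{d/2}\vol_t\Sigma\le CT^{n/2+n\eps}.
\]
Next apply it with $\varrho=T^{1-5\eps}$. This gives $\vol_tB_t(z_t,T^{1-5\eps})=T^{(n+d)/2+O(\eps)}$. Since $R\le1$, the constant path shows that $\ell(x_0,t)\le T$. So by \eqref{eq_quad} and \eqref{eq_dist}, every fixed point $x$ satisfies $\dist_t(x,z_t)\le CT$ for $T$ large. Using the Bishop--Gromov inequality again, we obtain
\[
\vol_tB_t(x,T)=T^{(n+d)/2+O(\eps)}.
\]
Since $\eps$ is arbitrary, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rigid}]
If $d<m$, then $n\ge k+2m\ge3d+2$, contrary to the assumption. So $d=m$, and the injective map $V_0\to\mathcal U$ is onto. Since $\Ric\in\mathcal U$, there is $u\in V_0$ with $\Ric=\nabla^2u$. This is the steady soliton equation.
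\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_diam}]
Noncollapsing gives $\diam_tM\ge c|t|^{1/2}$ for $t\ll0$, and \eqref{eq_dist} gives $\diam_tM\le C|t|$. If $d=0$, then Theorem \ref{thm_split} shows that $\diam_tM\le2|t|^{1/2+\eps}$. If $d\ge1$, then the image of the $1$-Lipschitz map $U$ contains a ball of radius $|t|^{1-5\eps}$, so $\diam_tM\ge|t|^{1-5\eps}$.
\end{proof}

\end{document}
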